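\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Stationary varifolds with small total boundary curvature]{Stationary varifolds with total boundary curvature at most $3\pi$ are disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset\R^n$ be a simple closed curve of total curvature at most $3\pi+\pi/n$, or at most $3.61\pi$ if $n=3$. We show that every $2$-varifold with bounded support which is stationary away from $\Gamma$ is a constant multiple of one embedded minimal disk. No rectifiability, density bound or boundary condition is assumed. In particular, in every codimension, $\Gamma$ bounds no other minimal surface or soap film, the disk minimizes area with every multiplicity, and it is the minimal hull of $\Gamma$.
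\end{abstract}

\maketitle
\pagestyle{plain}

\section*{Introduction}

Let $\Gamma\subset\R^n$, $n\geq3$, be a simple closed curve. Its total curvature $T(\Gamma)$ is the supremum of the total curvatures of its inscribed polygons. Nitsche \cite{ni} proved that an analytic curve in $\R^3$ with $T(\Gamma)\leq4\pi$ bounds exactly one minimal disk. Ekholm, White and Wienholtz \cite{eww} proved that, for all $n$, every classical minimal surface bounded by a curve with $T(\Gamma)\leq4\pi$ is embedded. For $C^{2,\alpha}$ curves in $\R^3$ with $T(\Gamma)<4\pi$, Tinaglia \cite{ti} bounded the curvature and the genus of the orientable ones in terms of the geometry of $\Gamma$.

The question behind these results is when the disk is the only solution. The bound $T(\Gamma)<4\pi$ is not enough, since such curves can bound minimal M\"obius strips and singular minimal varieties \cite[\S5, \S7]{eww}. Our main theorem gives uniqueness under a smaller bound, in every codimension and among all varifolds.

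\begin{theorem}\label{main}
Let $\Gamma\subset\R^n$ be a simple closed curve with
$$T(\Gamma)\leq 3\pi+\frac{\pi}{n}.$$
Then $\Gamma$ bounds an embedded minimal disk $D$ such that every stationary $2$-varifold in $\R^n\setminus\Gamma$ with bounded support is a constant multiple of $D$.
\end{theorem}

The varifold need not be rectifiable or have finite mass, and nothing is assumed about the way it meets $\Gamma$. So the theorem excludes surfaces of higher genus, nonorientable surfaces, films with triple junctions, and films that touch only part of the wire. In Section~\ref{constant} we raise the constant to $3.61\pi$ when $n=3$. We also show there that $T(\Gamma)<4\pi$ suffices under a topological condition on the height functions of $\Gamma$.

Here is the idea of the proof. Let $Z$ be the union of $D$ with the support of the varifold. Consider two connected subsets of $Z$ whose points on $\Gamma$ alternate. In a disk two such sets must meet. In $Z$ they might be separated by a slab, and we let $f(v)$ be the largest width of such a slab with normal $v$. The main step is to show that $f$ is a subharmonic function of $v$. This uses only the maximum principle for $Z$. Now $f$ is even, and it vanishes in every direction in which $\Gamma$ has a single local maximum. If $T(\Gamma)$ is small there are many such directions, and an eigenvalue estimate on the sphere gives $f\equiv0$. A covering space argument then shows that $Z=D$.

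The closest earlier result is due to White \cite{wh3}. Using mean curvature flow, he proved that a smooth minimal surface in $\R^3$ bounded by a smooth curve with $T(\Gamma)\leq3\pi$ is a disk. For orientable surfaces his constant is $(2\pi)^{3/2}e^{-1/2}\approx3.04\pi$. For $T(\Gamma)\leq3\pi$ and all $n$, \cite[Theorem 7.1]{eww} gives smoothness, but not uniqueness, of stationary rectifiable varifolds that have density at least one and satisfy a boundary condition. For curves in $\R^3$ on the boundary of a convex set, Meeks \cite{me} and Meeks and Yau \cite{my} proved that the disk is the only solution when $T(\Gamma)\leq4\pi$. In higher codimension, Sauvigny \cite{sa} proved uniqueness among disks for a class of polygons with total curvature less than $10\pi/3$.

Several ingredients of our proof are classical. Following sublevel sets of linear functions to the boundary goes back to Rad\'o \cite{ra}. Proposition~\ref{super} is a weak form of the fact that the support function of a minimal surface, extended homogeneously, is harmonic. Eigenvalue comparison on the sphere of directions is the method of Barbosa and do Carmo \cite{bdc}, and underlies Nitsche's theorem.

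It is conjectured that an \emph{orientable} minimal surface with $T(\Gamma)\leq4\pi$ is a disk \cite{eww,wh3}. We do not prove this conjecture. The conclusion of Theorem~\ref{main} is stronger, and it is false for some curves with $T(\Gamma)<4\pi$.

Section~\ref{proof} contains the proof of Theorem~\ref{main}, and Section~\ref{constant} the improvements of the constant. Section~\ref{appl} gives consequences for the Plateau problem and for minimal hulls.

\section{Proof of Theorem \ref{main}}\label{proof}

We start with the one property of stationary varifolds that we need. Write $h_v(x)=v\cdot x$. A \emph{continuum} is a nonempty compact connected set. Recall that a sequence of continua in a compact set has a subsequence converging to a continuum in the Hausdorff distance.

\begin{definition}\label{film}
A compact set $Z\supset\Gamma$ is a \emph{film} if the following holds. Whenever $G$ is a $C^2$ function near a point $x\in Z\setminus\Gamma$, and $G|_Z$ has a local maximum at $x$, the sum of the two smallest eigenvalues of $D^2G(x)$ is at most zero.
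\end{definition}

In the terminology of White \cite{wh2}, $Z\setminus\Gamma$ is a $(2,0)$ subset of $\R^n\setminus\Gamma$. The union of two films is a film.

If $V$ is a stationary $2$-varifold in $\R^n\setminus\Gamma$ with bounded support, then $\Gamma\cup\operatorname{spt}\|V\|$ is a film. Indeed, suppose that $G$ violates the condition at $x$. Subtracting $|y-x|^4$ from $G(y)$, we may assume that the maximum is strict. Let $\chi$ be smooth, nondecreasing, zero on $(-\infty,G(x)-\delta]$ and positive elsewhere. For small $\delta$, the field $\chi(G)\nabla G$ can be cut off to a small ball about $x$ without changing it near the part of the support inside that ball. Its divergence along a $2$-plane $P$ is
$$\chi'(G)|\nabla_PG|^2+\chi(G)\operatorname{tr}_PD^2G.$$
This is nonnegative in the ball and positive near $x$, which contradicts stationarity.

In the rest of this section $Z$ is a film.

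\begin{lemma}\label{rado}
For $v\neq0$ and $t\in\R$, every component of $Z\cap\{h_v\leq t\}$ meets $\Gamma$.
\end{lemma}

\begin{proof}
Suppose that a component of $Y=Z\cap\{h_v\leq t\}$ misses $\Gamma$. Since $Y$ is compact, this component lies in a set $C$ which is open and closed in $Y$ and misses $\Gamma$. Choose disjoint open neighborhoods $N$ of $C$ and $N'$ of $(Y\setminus C)\cup\Gamma$. For $t'>t$ close to $t$ we have $Z\cap\{h_v\leq t'\}\subset N\cup N'$, so $C'=N\cap Z\cap\{h_v\leq t'\}$ is compact. For small $\varepsilon>0$, the function $G=-h_v+\varepsilon|x|^2$ attains its maximum over $C'$ at a point where $h_v<t'$. That point is a local maximum of $G|_Z$ outside $\Gamma$. But $D^2G$ is positive definite, a contradiction.
\end{proof}

For disjoint nonempty compact sets $A,B\subset\Gamma$, define
$$a_{A,B}(v)=\min\Big\{\max_Kh_v:\ K\subset Z\text{ is a continuum meeting }A\text{ and }B\Big\}.$$
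This is the first height at which $Z$ connects $A$ to $B$. The function $a_{A,B}$ is positively homogeneous of degree one, and is Lipschitz on $\R^n$ with constant $\max_Z|x|$.

\begin{proposition}\label{super}
Let $a=a_{A,B}$, and let $O\subset\R^n\setminus\{0\}$ be an open set such that
\begin{equation}\label{terminals}
\Gamma\cap\{h_v\leq a(v)\}\subset A\cup B\qquad\text{for all }v\in O.
\end{equation}
Then $a$ is superharmonic in $O$.
\end{proposition}

\begin{proof}
By homogeneity we may assume that $O$ is a cone.

\smallskip
\noindent\textsl{Step 1: labels.} Let $z\in Z$ and $v\in O$ satisfy $h_v(z)<a(v)$. By Lemma~\ref{rado} and \eqref{terminals}, the component of $z$ in $Z\cap\{h_v\leq h_v(z)\}$ meets $A\cup B$. By the definition of $a$ it does not meet both sets. Call the one it meets the \emph{label} of $(z,v)$.

Taking limits of continua shows that the pairs with a given label form a relatively closed subset of $\{(z,v)\in Z\times O: h_v(z)<a(v)\}$. Hence the label is locally constant. If $z\in\Gamma$, the label is whichever of $A,B$ contains $z$, and so it does not depend on $v$.

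\smallskip
\noindent\textsl{Step 2: a test function.} Suppose that $a$ is not superharmonic. Then some $C^2$ function $\varphi$ touches $a$ from below at a point $v_0\in O$ where $\Delta\varphi(v_0)>0$. We may assume $v_0=e_n$. Since $a$ is linear on the ray through $e_n$, we have $\partial_n^2\varphi(e_n)\leq0$. So $\xi\mapsto\varphi(\xi,1)$, $\xi\in\R^{n-1}$, has positive Laplacian at $0$.

Translating $Z$ adds a linear function to $a$. After a translation and a rotation fixing $e_n$, we therefore have $a(e_n)=0$ and
$$a(\xi,1)\geq\frac12\sum_{i=1}^{n-1}r_i\xi_i^2\qquad\text{for }|\xi|\leq2\delta,$$
where all $r_i\neq0$, $r_1>0$ and $\sum r_i>0$. Here the $r_i$ are slightly smaller than the eigenvalues of the Hessian of $\varphi(\cdot,1)$, and $\delta>0$ is so small that these points $(\xi,1)$ lie in $O$. For $z\in Z$ put
$$g_z(\xi)=\sum_{i=1}^{n-1}\Big(\frac12r_i\xi_i^2-z_i\xi_i\Big)-z_n .$$
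If $|\xi|\leq2\delta$ and $g_z(\xi)>0$, then $h_{(\xi,1)}(z)<a(\xi,1)$. So $(z,(\xi,1))$ has a label, which we denote by $\ell(z,\xi)$.

Let $\xi^\pm=\pm\delta e_1$. For small $\eta\in\R^{n-1}$ orthogonal to $e_1$, let $\gamma_\eta$ be the polygonal path with vertices $\xi^-,\ \xi^-+\eta,\ \xi^++\eta,\ \xi^+$. By Step 1,
\begin{equation}\label{path}
g_z>0\text{ on }\gamma_\eta\quad\Longrightarrow\quad\ell(z,\xi^-)=\ell(z,\xi^+).
\end{equation}

\smallskip
\noindent\textsl{Step 3: a point with two labels.} Since $a(e_n)=0$, there is a continuum $K\subset Z\cap\{z_n\leq0\}$ meeting $A$ and $B$. The label $\ell(z,\xi^+)$ is defined and locally constant on $K\cap\{z_1\leq0\}$. The same is true of $\ell(z,\xi^-)$ on $K\cap\{z_1\geq0\}$. If the two agreed on $K\cap\{z_1=0\}$, they would give a locally constant function on $K$ taking both values. So there is a point $p\in K$ with
$$p_1=0,\qquad \ell(p,\xi^-)\neq\ell(p,\xi^+).$$
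By Step 1, $p\notin\Gamma$.

For $\eta\perp e_1$ we have $g_p(se_1+\eta)=\frac12r_1s^2+g_p(\eta)$. Thus \eqref{path} forces $g_p(\eta)\leq0$ for all small $\eta\perp e_1$. On the other hand $g_p(0)=-p_n\geq0$. It follows that $p=0$ and that $r_i<0$ for $2\leq i\leq n-1$. Write $\rho_i=-r_i$ for these $i$. Since $\sum r_i>0$,
\begin{equation}\label{radii}
0<\rho_i<r_1 .
\end{equation}

\smallskip
\noindent\textsl{Step 4: a barrier.} For $z\in Z$ near $0$, the labels $\ell(z,\xi^\pm)$ are still defined and different. Take $\eta=(0,-z_2/\rho_2,\dots,-z_{n-1}/\rho_{n-1})$. Then $g_z>0$ on the two short segments of $\gamma_\eta$, and for all $s$,
$$g_z(se_1+\eta)\ \geq\ G(z):=-z_n-\frac{z_1^2}{2r_1}+\sum_{i=2}^{n-1}\frac{z_i^2}{2\rho_i}.$$
By \eqref{path}, $G(z)\leq0=G(0)$. Hence, for $\Lambda>1/r_1$, the restriction of $\Lambda^{-1}e^{\Lambda G}$ to $Z$ has a local maximum at $0\in Z\setminus\Gamma$. The eigenvalues of its Hessian at $0$ are
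$$-\frac1{r_1},\ \frac1{\rho_2},\ \dots,\ \frac1{\rho_{n-1}},\ \Lambda .$$
By \eqref{radii}, any two of them have positive sum. This contradicts Definition~\ref{film}.
\end{proof}

We will need to add two connection heights without knowing that each one is superharmonic. The next lemma allows this. Its proof uses the sup-convolution, a standard device in the theory of viscosity solutions \cite{cil}.

\begin{lemma}\label{sum}
Let $\alpha_e$ $(e\in E)$ and $\beta_d$ $(d\in E')$ be finite families of Lipschitz functions on $\R^n$, and let $\mathcal R\subset E\times E'$ be nonempty. Suppose that for each $(e,d)\in\mathcal R$ the functions
$$\overline\alpha_d=\max\{\alpha_{e'}:(e',d)\in\mathcal R\},\qquad\overline\beta_e=\max\{\beta_{d'}:(e,d')\in\mathcal R\}$$
are subharmonic in an open set $O$. Then $F=\max_{(e,d)\in\mathcal R}(\alpha_e+\beta_d)$ is subharmonic in $O$.
\end{lemma}

\begin{proof}
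If $u$ is $L$-Lipschitz, set $u^\varepsilon(v)=\max_w\big(u(v+w)-|w|^2/2\varepsilon\big)$. The maximum is attained with $|w|\leq2L\varepsilon$. The function $u^\varepsilon$ is semiconvex and converges uniformly to $u$ as $\varepsilon\to0$. The operation commutes with finite maxima. It preserves subharmonicity at distance more than $2L\varepsilon$ from $\partial O$, because $u^\varepsilon$ is a continuous supremum of translates of $u$ minus constants. So it is enough to treat the case in which all $\alpha_e$ and $\beta_d$ are semiconvex.

In that case $F$, $\overline\alpha_d$ and $\overline\beta_e$ are semiconvex too. By Alexandrov's theorem, all these functions have second order Taylor expansions almost everywhere. Moreover, two of them have the same expansion at almost every point of the set where they coincide, as one sees at density points of that set.

Let $v\in O$ lie outside the exceptional null sets, and choose $(e,d)\in\mathcal R$ with $F(v)=\alpha_e(v)+\beta_d(v)$. By maximality, $\alpha_e(v)=\overline\alpha_d(v)$ and $\beta_d(v)=\overline\beta_e(v)$. Hence
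$$\Delta F(v)\geq\Delta\alpha_e(v)+\Delta\beta_d(v)=\Delta\overline\alpha_d(v)+\Delta\overline\beta_e(v)\geq0 .$$
The singular part of the distributional Laplacian of a semiconvex function is nonnegative. So $F$ is subharmonic.
\end{proof}

Define the \emph{gap function} of $Z$ by
\begin{equation}\label{gap}
f(v)=\max\Big\{0,\ \sup\big(\min_{K'}h_v-\max_Kh_v\big)\Big\}.
\end{equation}
The supremum is over all distinct points $x,x',y,y'$ lying in this cyclic order on $\Gamma$, and all continua $K,K'\subset Z$ with $x,y\in K$ and $x',y'\in K'$. The function $f$ is Lipschitz and positively homogeneous of degree one. Exchanging $K$ and $K'$ shows that it is even.

\begin{proposition}\label{sub}
The gap function is subharmonic on $\R^n$.
\end{proposition}

\begin{proof}
We check the mean value inequality on small spheres about each point $v_0$. It is clear if $f(v_0)=0$. If $f(v_0)>0$, it is enough to find a subharmonic function $F\leq f$ near $v_0$ with $F(v_0)=f(v_0)$. Write $h=h_{v_0}$.

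The supremum in \eqref{gap} is attained at $v_0$. Indeed, along a maximizing sequence consecutive points stay a definite distance apart, so the four limit points are distinct and in the same cyclic order. Let $K,K'$ be optimal, and choose $t,c,s$ with
$$t_0:=\max_Kh<t<c<s<s_0:=\min_{K'}h .$$
Let $I_1,\dots,I_k$ be the components of $\Gamma\cap\{h<c\}$ that meet $\{h\leq t\}$. Let $J_1,\dots,J_l$ be the components of $\Gamma\cap\{h>c\}$ that meet $\{h\geq s\}$. These are disjoint arcs, and there are finitely many by uniform continuity. Define the compact sets
$$A_i=I_i\cap\{h\leq t\},\qquad B_j=J_j\cap\{h\geq s\}.$$
For pairs of distinct indices $e=\{i,i'\}$ and $d=\{j,j'\}$, put
$$\alpha_e(v)=-a_{A_i,A_{i'}}(v),\qquad\beta_d(v)=-a_{B_j,B_{j'}}(-v).$$
Say that $e$ and $d$ \emph{cross} if $J_j\cup J_{j'}$ separates $I_i$ from $I_{i'}$ in $\Gamma$. Let $\mathcal R$ be the set of crossing pairs $(e,d)$ with $\alpha_e(v_0)\geq-t_0$ and $\beta_d(v_0)\geq s_0$, and let $F=\max_{\mathcal R}(\alpha_e+\beta_d)$. The continua $K,K'$ provide an element of $\mathcal R$. We have $F\leq f$ everywhere, and $F(v_0)\geq s_0-t_0=f(v_0)$.

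It remains to verify the hypothesis of Lemma~\ref{sum} near $v_0$. Fix $(e,d)\in\mathcal R$, with $d=\{j,j'\}$. Let $A$ and $B$ be the unions of the sets $A_i$ lying in the two components of $\Gamma\setminus(J_j\cup J_{j'})$. Then
$$-a_{A,B}=\max\{\alpha_{e'}: e'\text{ crosses }d\}.$$
If $e'$ crosses $d$ and $(e',d)\notin\mathcal R$, then $\alpha_{e'}(v_0)<-t_0\leq\alpha_e(v_0)$. Such terms do not affect the maximum near $v_0$, so $\overline\alpha_d=-a_{A,B}$ there. Since $a_{A,B}(v_0)\leq t_0<t$, for $v$ near $v_0$ we have
$$\Gamma\cap\{h_v\leq a_{A,B}(v)\}\subset\Gamma\cap\{h\leq t\}=A\cup B .$$
By Proposition~\ref{super}, $\overline\alpha_d$ is subharmonic near $v_0$. The same argument, with $-v_0$ in place of $v_0$, applies to $\overline\beta_e$.
\end{proof}

Next we show that a film with no gap has no points outside a spanning disk.

\begin{proposition}\label{top}
Suppose that $f\equiv0$. Let $X$ be a continuous map from the closed unit disk $\mathbb D$ into $Z$ which takes $\partial\mathbb D$ homeomorphically onto $\Gamma$. Then $X(\mathbb D)=Z$.
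\end{proposition}

\begin{proof}
Suppose that $z\in Z\setminus X(\mathbb D)$. For $\zeta\in\mathbb D$ put $y=X(\zeta)$ and $v=y-z$, so that $h_v(y)>h_v(z)$. Let $P(\zeta)$ be the intersection of $\Gamma$ with the component of $y$ in $Z\cap\{h_v\geq h_v(y)\}$. Let $Q(\zeta)$ be the intersection of $\Gamma$ with the component of $z$ in $Z\cap\{h_v\leq h_v(z)\}$. These compact sets are disjoint, and they are nonempty by Lemma~\ref{rado}. Taking limits of continua shows that both are upper semicontinuous: a neighborhood of $P(\zeta)$ contains $P(\zeta')$ for all $\zeta'$ near $\zeta$, and likewise for $Q$.

Since $f(v)=0$, no two points of $P(\zeta)$ alternate with two points of $Q(\zeta)$. So $P(\zeta)$ lies in a single component of $\Gamma\setminus Q(\zeta)$. Let $I(\zeta)$ be the smallest closed arc of that component, possibly a point, which contains $P(\zeta)$.

The arc $I$ is also upper semicontinuous. To see this, let $W\supset I(\zeta)$ be an open arc whose closure misses $Q(\zeta)$. For $\zeta'$ near $\zeta$, the arc $W$ contains $P(\zeta')$ and misses $Q(\zeta')$. Hence $I(\zeta')\subset W$.

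Let $\R\to\Gamma$ be the universal covering, and let $\mathcal E$ be the set of pairs $(\zeta,\widetilde I)$, where $\widetilde I\subset\R$ is a lift of $I(\zeta)$. Each lift $\widetilde W$ of an arc $W$ as above defines a section of $\mathcal E\to\mathbb D$ near $\zeta$, by selecting the lift of $I(\zeta')$ inside $\widetilde W$. By upper semicontinuity, two such sections differ by a locally constant deck transformation. So they make $\mathcal E$ a covering space of $\mathbb D$. Since $\mathbb D$ is simply connected, there is a global continuous section $\zeta\mapsto\widetilde I(\zeta)$.

For $\zeta\in\partial\mathbb D$ we have $X(\zeta)\in P(\zeta)\subset I(\zeta)$. Choosing the preimage of $X(\zeta)$ in $\widetilde I(\zeta)$ gives a continuous lift of $X|_{\partial\mathbb D}$ to $\R$. This is impossible for a homeomorphism onto $\Gamma$.
\end{proof}

We now collect what has been proved. Let $\sigma$ be the invariant probability measure on $S^{n-1}$. Let $U(\Gamma)\subset S^{n-1}$ be the set of directions $v$ for which there are points $x,x',y,y'$, in this cyclic order on $\Gamma$, with
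$$\max\{h_v(x),h_v(y)\}<\min\{h_v(x'),h_v(y')\}.$$
This set is open and is invariant under $v\mapsto-v$. For $v\in U(\Gamma)$, the function $h_v|_\Gamma$ has at least two local maxima. Milnor \cite[Theorem 3.1]{mi} proved that $T(\Gamma)$ is $2\pi$ times the average number of local maxima of $h_v|_\Gamma$. Therefore
\begin{equation}\label{milnor}
T(\Gamma)\geq2\pi\big(1+\sigma(U(\Gamma))\big).
\end{equation}

If $T(\Gamma)\leq4\pi$, then $\Gamma$ is rectifiable and so bounds a Douglas--Rad\'o disk $D$. By \cite[Theorems 2.1 and 4.1]{eww}, $D$ is embedded up to the boundary and has no interior branch points. In particular $D$ is a film.

\begin{proposition}\label{alt}
Suppose that $T(\Gamma)\leq4\pi$. Then at least one of the following holds.
\begin{enumerate}
\item[(I)] Every film is contained in $D$, and every stationary $2$-varifold in $\R^n\setminus\Gamma$ with bounded support is a constant multiple of $D$.
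\item[(II)] There is an even Lipschitz function $f\geq0$ on $S^{n-1}$, not identically zero, which vanishes outside $U(\Gamma)$ and satisfies $\Delta_{S^{n-1}}f+(n-1)f\geq0$ weakly. In particular,
\begin{equation}\label{energy}
\int|\nabla f|^2\,d\sigma\leq(n-1)\int f^2\,d\sigma .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that some film $Z'$ is not contained in $D$, and let $f$ be the gap function of $Z=Z'\cup D$. By Proposition~\ref{top}, $f\not\equiv0$. Its restriction to the sphere vanishes outside $U(\Gamma)$ by definition. Proposition~\ref{sub} and homogeneity give the differential inequality, and testing with $f$ gives \eqref{energy}. So (II) holds.

Otherwise every varifold as in (I) is supported in $D\setminus\Gamma$, which is a connected, smooth, properly embedded surface in $\R^n\setminus\Gamma$. The constancy theorem \cite[Theorem 41.1]{si} says that a stationary $2$-varifold supported in such a surface is a constant multiple of it.
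\end{proof}

\noindent{\it Proof of Theorem \ref{main}.} We rule out (II). The first nonzero eigenvalue of the Laplacian on even functions on $S^{n-1}$ is $2n$. So \eqref{energy} gives
$$2n\Big(\int f^2\,d\sigma-\Big(\int f\,d\sigma\Big)^2\Big)\leq(n-1)\int f^2\,d\sigma .$$
With the Cauchy--Schwarz inequality, this yields
$$\frac{n+1}{2n}\int f^2\,d\sigma\leq\Big(\int f\,d\sigma\Big)^2<\sigma(\{f>0\})\int f^2\,d\sigma .$$
The last inequality is strict because $f$ is continuous and, by \eqref{milnor}, vanishes somewhere, so that it is not constant on $\{f>0\}$. Thus $\sigma(U(\Gamma))>\frac12+\frac1{2n}$. By \eqref{milnor}, $T(\Gamma)>3\pi+\pi/n$, contrary to the hypothesis.\qed

\medskip
\noindent{\bf Remarks}
\begin{enumerate}
\item For $n\geq4$ the constant cannot be raised to $3.83\pi$. The map
$$(t,\theta)\mapsto(2\sinh t\;e^{i\theta},\ \cosh2t\;e^{2i\theta})\in\mathbb C^2,\qquad|\sinh t|\leq1/\sqrt2,$$
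parametrizes a piece of a well-known minimal M\"obius strip (see \cite{fs}). Its boundary is the curve $(\sqrt2e^{i\theta},2e^{2i\theta})$, whose total curvature is $2\pi\sqrt{11/3}<3.83\pi$. We do not know the best constant for any $n$.
\item The support has to be bounded, since any plane is stationary in $\R^n\setminus\Gamma$.
\end{enumerate}

\section{The constant}\label{constant}

Alternative (II) of Proposition~\ref{alt} concerns only the set $U(\Gamma)$. We give two more ways to exclude it.

\begin{theorem}\label{three}
If $\Gamma\subset\R^3$ is a simple closed curve with $T(\Gamma)\leq3.61\pi$, then the conclusion of Theorem~\ref{main} holds.
\end{theorem}

\begin{proof}
Suppose that (II) holds. By \eqref{milnor}, $p:=\sigma(\{f>0\})\leq0.805$.

In the round projective plane, the isoperimetric regions are the round disks and their complements \cite{hhm}. So an antipodally symmetric subset of $S^2$ of $\sigma$-measure $s$ has perimeter at least $4\pi J(s)$, where
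$$J(s)^2=s(2-s)\quad\text{for }s\leq\tfrac12,\qquad J(s)^2=1-s^2\quad\text{for }s\geq\tfrac12 .$$
Let $u$ be the decreasing rearrangement of $f$ on $[0,p]$. Then $u(p)=0$ and $u\not\equiv0$. The sets $\{f>t\}$ are antipodally symmetric, so the P\'olya--Szeg\H o inequality applies with the profile $J$. Together with \eqref{energy}, it gives
\begin{equation}\label{ps}
\int_0^pJ^2u'^2\,ds\leq\int|\nabla f|^2\,d\sigma\leq2\int_0^pu^2\,ds .
\end{equation}

Let $c=\frac12-\frac38\log3$, so that $0<c<0.0881$, and define
$$w(s)=\begin{cases}1-s,&0\leq s\leq\frac12,\\[1mm]
\dfrac34\Big(1-\dfrac s2\log\dfrac{1+s}{1-s}\Big)-cs,&\frac12\leq s<1.\end{cases}$$
Both formulas give $w(\frac12)=\frac12$ and $w'(\frac12)=-1$, and $(J^2w')'+2w=0$ on both intervals. The function $w$ is decreasing, and $w(0.805)>0.078-0.071>0$. So $w>0$ on $[0,p]$. Since $J(0)=0$ and $u(p)=0$, integration by parts gives
$$\int_0^p\big(J^2u'^2-2u^2\big)\,ds=\int_0^pJ^2w^2\big((u/w)'\big)^2\,ds>0 .$$
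This contradicts \eqref{ps}.
\end{proof}

The second result covers the whole range $T(\Gamma)<4\pi$. It shows that uniqueness can fail there only if one can turn a direction into its opposite while keeping at least two local maxima on $\Gamma$.

\begin{theorem}\label{four}
Let $\Gamma\subset\R^n$ be a simple closed curve with $T(\Gamma)<4\pi$. If no path in $U(\Gamma)$ joins two antipodal points, then the conclusion of Theorem~\ref{main} holds. For $n=3$, this is the case whenever some path in $S^2\setminus U(\Gamma)$ joins two antipodal points.
\end{theorem}

\begin{proof}
Suppose that (II) holds, and let $\Omega$ be a component of $\{f>0\}$. The function equal to $f$ on $\Omega$ and to zero elsewhere is Lipschitz. Using it as a test function gives $\int_\Omega|\nabla f|^2\leq(n-1)\int_\Omega f^2$. The first Dirichlet eigenvalue of a hemisphere is $n-1$, so the spherical Faber--Krahn inequality \cite{sp} gives $\sigma(\Omega)\geq\frac12$.

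Since $f$ is even, $-\Omega$ is also a component of $\{f>0\}$. By \eqref{milnor}, $\sigma(U(\Gamma))<1$. Hence $\Omega=-\Omega$, and $\Omega\subset U(\Gamma)$ contains a path joining antipodal points.

The last assertion holds because any two noncontractible loops in the projective plane intersect.
\end{proof}

\section{Applications}\label{appl}

In this section $\Gamma$ satisfies the hypotheses of Theorem~\ref{main}, \ref{three} or \ref{four}. In each case we have proved that alternative (I) of Proposition~\ref{alt} holds.

As in \cite{eww}, a classical minimal surface bounded by $\Gamma$ is a continuous, possibly branched, conformal harmonic map of a compact surface, orientable or not, which takes the boundary homeomorphically onto $\Gamma$.

\begin{corollary}
The disk $D$ is the only classical minimal surface bounded by $\Gamma$.
\end{corollary}

\begin{proof}
Such a surface is embedded by \cite[Theorems 2.1 and 4.1]{eww}. It defines a stationary varifold in $\R^n\setminus\Gamma$, so its image is $D$.
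\end{proof}

For these curves, the genus bound of \cite{ti} is therefore zero, and the conjecture in \cite[\S5]{eww} holds in every codimension.

In $\R^4$, the least area bounded by $k$ times a curve can be less than $k$ times the least area bounded by the curve \cite{yo,wh1}. This does not happen for our curves.

\begin{corollary}
Suppose also that $\Gamma$ is smooth. For every integer $k\geq1$, the only mass-minimizing integral current with boundary $k[\Gamma]$ is $k[D]$. For every integer $m\geq2$, every mass-minimizing flat chain mod $m$ with boundary $[\Gamma]$ is supported in $D$.
\end{corollary}

\begin{proof}
In both cases a minimizer lies in the convex hull of $\Gamma$ and is stationary in $\R^n\setminus\Gamma$. So it is supported in $D$. By \cite[Theorem 3.2]{eww}, $D$ is a smooth embedded manifold with boundary. By the constancy theorem for currents, an integral current supported in $D$ with boundary $k[\Gamma]$ equals $k[D]$.
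\end{proof}

A continuous function on $\R^n$ is \emph{$2$-plurisubharmonic} if its restriction to every affine $2$-plane is subharmonic. The \emph{minimal hull} $\widehat\Gamma$ is the set of points $x$ such that $u(x)\leq\max_\Gamma u$ for all such functions $u$ (see \cite{hl,df}). It plays the role for minimal surfaces that the polynomial hull plays for complex curves.

\begin{theorem}
The minimal hull of $\Gamma$ is $D$.
\end{theorem}

\begin{proof}
Let $u$ be $2$-plurisubharmonic. Mollify $u$ and add $\varepsilon|x|^2$. By Definition~\ref{film}, the resulting function attains its maximum over $D$ on $\Gamma$. Passing to the limit gives $D\subset\widehat\Gamma$.

For the other inclusion it is enough to show that the compact set $\widehat\Gamma$ is a film. We follow Rosay's proof of the local maximum principle for polynomial hulls \cite{ro}. Suppose that $G$ violates Definition~\ref{film} at $x\in\widehat\Gamma\setminus\Gamma$. Subtract $|y-x|^4$ and a suitable constant from $G(y)$. Then there is a closed ball $B\subset\R^n\setminus\Gamma$ centered at $x$ such that $G$ is $2$-plurisubharmonic near $B$, $G(x)>0$, and $G<0$ on $\widehat\Gamma\cap\partial B$.

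The compact set $\partial B\cap\{G\geq0\}$ misses $\widehat\Gamma$. So there are finitely many $2$-plurisubharmonic functions $u_j$ and a constant $C>0$ such that
$$u=C\max_j\big(u_j-\max_\Gamma u_j\big)_+$$
satisfies $u>G$ on $\partial B$. The function equal to $\max\{u,G\}$ in $B$ and to $u$ outside $B$ is $2$-plurisubharmonic. It vanishes on $\Gamma$ and is positive at $x$. This contradicts $x\in\widehat\Gamma$.
\end{proof}

\end{document}
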